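\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}

\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\hF}{\widehat{F}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\dv}{div}

\title[Optimal destabilization in positive characteristic]{Optimal destabilization and uniform K-stability in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

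\begin{document}

\begin{abstract}
We prove the optimal destabilization conjecture in every positive characteristic and every dimension $n$: if the $\delta$-invariant of a log Fano pair satisfies $0<\delta<\frac{n+1}{n}$, then it is computed by a prime divisor. It follows that a log Fano pair all of whose $\beta$-invariants are positive has $\delta>1$. The proof uses the Cartier operator in place of resolution of singularities, the minimal model program and boundedness of complements.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{section1}

Let $(X,\Delta)$ be a log Fano pair of dimension $n$. For a prime divisor $E$ over $X$, let $A(E)$ be its log discrepancy, and put
$$S(E)=\frac{1}{(-K_X-\Delta)^n}\int_0^\infty \vol(-K_X-\Delta-xE)\,\mathrm{d}x,\qquad \delta(X,\Delta)=\inf_E\frac{A(E)}{S(E)}.$$
In characteristic zero, the pair is K-stable if and only if $\beta(E)=A(E)-S(E)$ is positive for every $E$, and it is uniformly K-stable if and only if $\delta(X,\Delta)>1$ \cite{Fuj19,Li17,FO18,BJ20,BX19}. These two valuative conditions make sense in any characteristic.

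The \emph{optimal destabilization conjecture} predicts that the infimum is attained when $\delta(X,\Delta)\le 1$; see \cite{BX19,BLZ22} and \cite[Conjecture 5.1]{ZZ19}. Zhou and Zhuang \cite{ZZ19} showed that over $\mathbb{C}$ it amounts to the agreement of twisted K-stability with its uniform version. In characteristic zero it was proved by Liu, Xu and Zhuang \cite{LXZ22}, in the larger range $\delta<\frac{n+1}{n}$, after the existence of a quasi-monomial minimizer had been established in \cite{BJ20,Xu20,BLX22}. That proof depends on resolution of singularities, the minimal model program \cite{BCHM10} and boundedness of complements \cite{Bir19}. The lack of such tools is the basic obstacle to K-stability theory in positive characteristic, as discussed in \cite[Section 2]{XZ26}.

In this paper we prove the conjecture in positive characteristic.

\begin{theorem}[=Theorem \ref{thm:main}]\label{intro:main}
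Let $(X,\Delta)$ be an $n$-dimensional log Fano pair over an algebraically closed field of characteristic $p>0$. If $0<\delta(X,\Delta)<\frac{n+1}{n}$, then there is a prime divisor $E$ over $X$ with $\frac{A(E)}{S(E)}=\delta(X,\Delta)$.
\end{theorem}

There is no restriction on $p$ or $n$, and the pair need not be $F$-pure or admit a resolution. The inequality $\delta>0$ holds for smooth Fano varieties, for strongly $F$-regular pairs, and whenever log resolutions exist (Remark \ref{rem:positive}). It does not have to be assumed in the following consequence.

\begin{theorem}[=Theorem \ref{thm:criteria}]\label{intro:criteria}
Let $(X,\Delta)$ be a log Fano pair over an algebraically closed field of characteristic $p>0$, and let $0<\mu\le 1$. The following are equivalent:
\begin{enumerate}
\item $\delta(X,\Delta)>\mu$.
\item The numbers $A(E)-\mu S(E)$, for $E$ over $X$, have a positive lower bound.
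\item $A(E)-\mu S(E)>0$ for every prime divisor $E$ over $X$.
\end{enumerate}
\end{theorem}

For $\mu=1$ this says that K-stability and uniform K-stability, in the valuative sense, coincide. For general $\mu$ it is the valuative form of \cite[Conjecture 5.2]{ZZ19}.

Both theorems come from a description of all real valuations computing $\delta$. Their log discrepancies are defined through Frobenius, following Canton \cite{Can20}.

\begin{theorem}[=Theorem \ref{thm:linear}]\label{intro:linear}
Under the assumptions of Theorem \ref{intro:main}, every valuation computing $\delta(X,\Delta)$ is a monomial valuation $v_\xi$ on a birational model, with rationally independent weights $\xi$. Moreover, $v_{\xi'}$ computes $\delta(X,\Delta)$ for all $\xi'$ sufficiently close to $\xi$.
\end{theorem}

One part of \cite{LXZ22} is not recovered here. We do not prove that the filtration induced by $E$ is finitely generated. So we make no claim about the rationality of $\delta$, or about K-stability defined by test configurations.

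The idea of the proof is as follows. The log discrepancy of a valuation is an operator norm of the Cartier operator. Since the pair is log Fano, this operator acts on the anticanonical ring, so the same norm makes sense for any filtration of that ring, and it is convex for elementary reasons. From a filtration we extract valuations without increasing the norm (Proposition \ref{prop:extract}). We then show that a minimizer is determined by its log discrepancy and its values on finitely many sections (Proposition \ref{prop:rigid}). These two facts force the midpoint of the filtrations of $v_{\xi+\eta}$ and $v_{\xi-\eta}$ to be asymptotically that of $v_\xi$, which gives Theorem \ref{intro:linear}.

Several ingredients are adapted from earlier work. The definition in \cite{Can20} rests on a formula of Cascini, Musta\c{t}\u{a} and Schwede. The construction of a minimizer as a limit follows Blum and Jonsson \cite{BJ20}, with Frobenius replacing multiplier ideals; a related use of Frobenius roots appears in \cite{TT26}. Geodesics of filtrations were used to prove uniqueness theorems in \cite{XZ21,BLXZ23}. Our use of almost orthogonal bases is in the spirit of Temkin's work on K\"ahler seminorms \cite{Tem16}. We also use the local uniformization of Abhyankar valuations by Knaf and Kuhlmann \cite{KK05}.

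Section \ref{section2} sets up the Cartier operator and the basic estimates. In Section \ref{section3} we construct a valuation computing $\delta$, and in Section \ref{section4} we show that every such valuation is Abhyankar. The three theorems above are proved in Section \ref{section5}.

\section{Notation and preliminaries}\label{section2}

The ground field $k$ is algebraically closed of characteristic $p>0$, and $q=p^e$ with $e\ge1$. A \emph{log Fano pair} $(X,\Delta)$ consists of a normal projective variety $X$ of dimension $n\ge 1$ and an effective $\bQ$-divisor $\Delta$ such that $-K_X-\Delta$ is $\bQ$-Cartier and ample, and $A(E)>0$ for all prime divisors $E$ over $X$. We fix such a pair and write $K=k(X)$ and $\delta=\delta(X,\Delta)$.

Valuations are real valued and trivial on the ground field. For a valuation $v$ of $K$, let $d(v)$ be the sum of its rational rank and the transcendence degree of its residue field. Abhyankar's inequality gives $d(v)\le n$, and $v$ is \emph{Abhyankar} if equality holds. The Abhyankar valuations of rational rank one are the \emph{divisorial} ones, that is, the positive multiples of the $\ord_E$.

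\subsection{The Cartier operator}

Let $t=(t_1,\dots,t_n)$ be a separating transcendence basis of $K/k$, or equivalently a $p$-basis of $K$. Every $f\in K$ has a unique expansion
\begin{equation}\label{eq:expansion}
f=\sum_{\alpha\in I_q}f_\alpha^q\,t^\alpha,\qquad f_\alpha\in K,\quad I_q=\{0,\dots,q-1\}^n.
\end{equation}
Put $\dlog t=\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_n}{t_n}$. The Cartier operator $C$ on $\Omega^n_{K/k}$ is given by $C^e(f\dlog t)=f_0\dlog t$, and it does not depend on $t$ \cite[Section 1.3]{BK05}. For a nonzero $n$-form $\omega$, define $\phi_\omega\colon K\to K$ by $C(f\omega)=\phi_\omega(f)\omega$. This map is additive, and $\phi_\omega^e(g^qf)=g\,\phi_\omega^e(f)$.

\begin{definition}[cf.\ \cite{Can20}]
For a valuation $v$ of $K$, we set
$$a(v,\omega)=\sup_{\phi_\omega(f)\ne0}\frac{v(f)-p\,v(\phi_\omega(f))}{p-1}=\sup_{\phi_\omega(f)=1}\frac{v(f)}{p-1}\ \in\bR\cup\{\infty\}.$$
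\end{definition}

The two suprema agree, as one sees by dividing $f$ by $\phi_\omega(f)^p$. Iteration and the identity $\phi_{g\omega}(f)=g^{-1}\phi_\omega(gf)$ give
\begin{equation}\label{eq:basic}
v(\phi_\omega^e(f))\ge\frac{v(f)-(q-1)a(v,\omega)}{q},\qquad a(v,g\omega)=a(v,\omega)+v(g).
\end{equation}
We have $a(v,\dlog t)\ge 0$, because $\phi_{\dlog t}(1)=1$. Since $f_\alpha=\phi^e_{\dlog t}(t^{-\alpha}f)$, the terms of \eqref{eq:expansion} satisfy
\begin{equation}\label{eq:terms}
v(f_\alpha^qt^\alpha)\ge v(f)-(q-1)\,a(v,\dlog t).
\end{equation}

Let $\cO$ be the local ring at a smooth, not necessarily closed, point of a model of $K$. Let $t_1,\dots,t_\rho$ be regular parameters of $\cO$. For $\xi\in\bR_{>0}^\rho$, the \emph{monomial valuation} $v_\xi$ gives $t_i$ the weight $\xi_i$. It is divisorial when $\xi$ is rational. Choose $t_{\rho+1},\dots,t_n\in\cO$ lifting a $p$-basis of the residue field. We call $t=(t_1,\dots,t_n)$ \emph{adapted} to $v_\xi$. The graded ring of $\cO$ for $v_\xi$ is a polynomial ring in $\rho$ variables over the residue field, and the initial forms of the $t^\alpha$, $\alpha\in I_p$, are linearly independent over its subring of $p$-th powers. So $t$ is a $p$-basis, and $v_\xi(f)=\min_\alpha v_\xi(f_\alpha^pt^\alpha)$. Hence
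\begin{equation}\label{eq:adapted}
a(v_\xi,\dlog t)=0.
\end{equation}
The case $\rho=1$ shows that $a(\ord_E,\omega)=1+\ord_E(\omega)$.

\subsection{The anticanonical ring}

Fix $r>0$ such that $-r(K_X+\Delta)$ is a very ample Cartier divisor. A general linear projection gives a finite separable morphism $\pi\colon X\to\bP^n$. Let $H_0,\dots,H_n$ be the pullbacks of the coordinate hyperplanes, and let $x=(x_1,\dots,x_n)$ be the pullbacks of the affine coordinates, so that $\dv x_i=H_i-H_0$. From now on we put
$$\omega=\dlog x,\qquad \phi=\phi_\omega,\qquad L=-\dv\omega-\Delta=H_0+\dots+H_n-B.$$
Here $B$ is the sum of $\Delta$ and the ramification divisor of $\pi$, so $B\ge0$. Let
$$R=\bigoplus_{m\in\bN}R_m,\qquad R_m=\{f\in K^*\mid \dv f+mL\ge0\}\cup\{0\},\qquad N_m=\dim R_m.$$
A \emph{section} is a homogeneous element of $R$, that is, a rational function together with a degree. Choose $s_i\in R_r$ with $\dv s_i+rL=H_i$ and $x_i=s_i/s_0$. We also fix a positive multiple $m_0$ of $r$ and a nonzero $h_0\in R_{m_0}$ such that
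$$D_0:=\dv h_0+m_0L\ge B+nH_0.$$

The \emph{log discrepancy} of a valuation $v$ is
$$A(v)=a(v,\omega)+v(L),\qquad\text{where } v(L)=-\tfrac1r\min_i v(s_i)$$
is the value of $v$ on the $\bQ$-Cartier divisor $L$. It is homogeneous in $v$, and $A(\ord_E)=A(E)$.

\begin{lemma}\label{lem:ring}
\begin{enumerate}
\item If $r\mid m$, then $\phi^e(R_{qm+q-1})\subseteq R_m$.
\item For every nonzero $f\in R_m$ with $m>0$, there are $q\le pm\deg\pi$ and a multiple $g\in R_{(q-1)(m_0+1)}$ of $f$ in $R$ such that $\phi^e(gh_0)=h_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $D$ be a prime divisor on $X$, with coefficient $l$ in $L$. As $\Delta\ge0$, we have $a(\ord_D,\omega)=A(D)-l\le 1-l$. For $f\in R_{qm+q-1}$, \eqref{eq:basic} gives $\ord_D\phi^e(f)\ge -ml-\frac{q-1}{q}$. Since $ml$ is an integer, $\ord_D\phi^e(f)\ge -ml$.

(2) The norm of $f^r$ under $\pi$ is a nonzero form $P$ of degree $l=m\deg\pi$ in $s_0,\dots,s_n$, and it is a multiple of $f$ in $R$. Rescale $P$ so that some monomial $s^\alpha$ has coefficient $1$, and choose $q$ with $l<q\le pl$. Then $Ps^{-\alpha}$ is a Laurent polynomial in $x$ with constant term $1$ and exponents in $(-q,q)$, so $\phi^e(Ps^{-\alpha})=1$. The divisor $(q-1)(D_0+L)-\sum\alpha_iH_i$ is effective, so $s^{-\alpha}h_0^{q-1}$ is a section of degree $(q-1)(m_0+1)-rl$. Take $g=Ps^{-\alpha}h_0^{q-1}$.
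\end{proof}

\subsection{Filtrations}

A \emph{filtration} is a function $F$ from sections to $[0,\infty]$ such that $F(0)=\infty$, $F$ vanishes on $k^*\subset R_0$, and
$$F(fg)\ge F(f)+F(g),\qquad F(f+f')\ge\min\{F(f),F(f')\}\quad\text{if }\deg f=\deg f'.$$
We write $F^\lambda R_m=\{f\in R_m\mid F(f)\ge\lambda\}$. The filtration is \emph{linearly bounded} if $F(f)/\deg f$ is bounded on nonzero sections of positive degree. A valuation $v$ and a real number $b\ge 0$ define filtrations
$$F_v(f)=v(f)+v(L)\deg f,\qquad F_{v,b}(f)=F_v(f)+b\deg f.$$

\begin{definition}
Let $a\in\bR$. A filtration $F$ is \emph{$a$-compatible} if for all $e$, all multiples $m$ of $r$ and all $f\in R_{qm+q-1}$, the section $\phi^e(f)\in R_m$ satisfies
$$F(\phi^e(f))\ge\frac{F(f)-(q-1)a}{q}.$$
\end{definition}

If $A(v)<\infty$, then $F_v$ is $A(v)$-compatible by \eqref{eq:basic}. If $F$ is $a$-compatible and $F(h_0)<\infty$, then in the notation of Lemma \ref{lem:ring}(2) we get
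\begin{equation}\label{eq:izumi}
0\le F(f)\le F(g)\le (q-1)(F(h_0)+a)\le p\deg\pi\cdot(F(h_0)+a)\deg f.
\end{equation}
Such a filtration is therefore linearly bounded.

\subsection{Various invariants}

Let $F$ be linearly bounded. A basis $f_1,\dots,f_{N_m}$ of $R_m$ is \emph{orthogonal} for $F$ if $F(\sum c_if_i)=\min_{c_i\ne0}F(f_i)$ for all $c_i\in k$. Any two filtrations of a finite dimensional vector space have a common orthogonal basis. For positive multiples $m$ of $r$, put
$$S_m(F)=\max\frac{1}{mN_m}\sum_iF(f_i)=\frac1{mN_m}\int_0^\infty\dim F^\lambda R_m\,\mathrm{d}\lambda.$$
The maximum is over all bases, and it is attained by the orthogonal ones.

We recall the following from \cite{BC11} and \cite[Section 2]{BJ20}; the proofs use only Okounkov bodies and work in any characteristic. The limit $S(F)=\lim S_m(F)$ exists, and it is the integral over $\lambda\ge0$ of the normalized volume of the Okounkov body of $\bigoplus_mF^{\lambda m}R_m$. Also $S(F_{\ord_E})=S(E)$. We write $S_m(v)$ and $S(v)$ for $S_m(F_v)$ and $S(F_v)$.

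The \emph{homogenization} $\hF(f)=\lim_jF(f^j)/j$ is a filtration with $\hF\ge F$ and $\hF(f^j)=j\hF(f)$. If $\hF(f)>\lambda\deg f$, then a power of $f$ lies in $\bigoplus_mF^{\lambda m}R_m$. So the description by Okounkov bodies gives
\begin{equation}\label{eq:homog}
S(\hF)=S(F).
\end{equation}

\begin{remark}\label{rem:positive}
By \eqref{eq:izumi}, $S(E)\le p\deg\pi\cdot(A(E)+\ord_E D_0)$. So $\delta>0$ as soon as $(X,\Delta+\epsilon D_0)$ is log canonical for some $\epsilon>0$. This holds if $(X,\Delta+D_0)$ has a log resolution. It also holds if $(X,\Delta)$ is strongly $F$-regular, because strong $F$-regularity survives a small increase of the boundary and implies that the pair is klt \cite{HW02}.
\end{remark}

\begin{lemma}\label{lem:uniform}
There is a sequence $\epsilon_m\to0$ such that, for all large multiples $m$ of $r$ and all valuations $v$ with $0\le A(v)<\infty$,
$$S_m(v)\le(1+\epsilon_m)S(v)\qquad\text{and}\qquad S(v)\le(1+\epsilon_m)S_m(v)+\epsilon_mA(v).$$
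\end{lemma}

\begin{proof}
Since $D_0\ge B+nH_0$, the functions $x^\alpha h_0^q$, $\alpha\in I_q$, lie in both $R_{qm_0}$ and $R_{qm_0+q-1}$. They form a basis of $K$ over $K^q$. Put $m'=m+m_0$. We get injective semilinear maps
\begin{align*}
R_m^{\oplus I_q}&\to R_{qm'},& (g_\alpha)&\mapsto\textstyle\sum_\alpha x^\alpha h_0^qg_\alpha^q,\\
R_{qm}&\to R_{m'}^{\oplus I_q},& g&\mapsto(\phi^e(x^\alpha h_0^qg))_\alpha.
\end{align*}
As $k$ is perfect, they preserve dimensions of subspaces. Since $F_v$ is $A(v)$-compatible, it follows that
$$q^n\dim F_v^\lambda R_m\le\dim F_v^{q\lambda}R_{qm'},\qquad \dim F_v^{q\lambda}R_{qm}\le q^n\dim F_v^{\lambda-A(v)}R_{m'}.$$
Integrate over $\lambda\ge0$, divide by $q^n$ and let $q\to\infty$. With $V=(L^n)/n!$, this gives
$$mN_mS_m(v)\le V(m')^{n+1}S(v),\qquad Vm^{n+1}S(v)\le N_{m'}\bigl(m'S_{m'}(v)+A(v)\bigr).$$
The lemma follows because $N_m/m^n\to V$.
\end{proof}

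\begin{lemma}\label{lem:gain}
Let $u,v$ be valuations of finite log discrepancy, and let $b\ge0$ be such that $F_{u,b}\ge F_v$. Put $M=\sup\frac{F_{u,b}(f)-F_v(f)}{\deg f}$, where $f$ runs over nonzero sections of positive degree. Then $b\le M$ and
$$S(u)+b\ge S(v)+\frac{M}{n+1}.$$
\end{lemma}

\begin{proof}
Some $s_i$ has $F_v(s_i)=0$, so $b\le M$. Let $f\in R_l$ be nonzero with $l>0$. Passing to a power, we may assume $r\mid l$. Put $\gamma=F_{u,b}(f)-F_v(f)$. Choose a basis $f_i$ of $R_m$ that is orthogonal for $F_v$ and for the $f$-adic filtration, and let $j_i$ be the $f$-adic order of $f_i$. Then $F_{u,b}(f_i)\ge F_v(f_i)+j_i\gamma$, and
$$\frac{1}{mN_m}\sum_ij_i=\frac1{mN_m}\sum_{j\ge1}N_{m-jl}\longrightarrow\frac{1}{(n+1)l}.$$
Hence $S(u)+b\ge S(v)+\frac{\gamma}{(n+1)l}$.
\end{proof}

\subsection{Change of ground field}

Let $k'\supseteq k$ be algebraically closed. All the data above extend to $X_{k'}$, with $\phi(f\otimes c)=\phi(f)\otimes c^{1/p}$. A valuation $v$ extends by the rule $v_{k'}(\sum f_j\otimes c_j)=\min v(f_j)$, where the $c_j$ are linearly independent over $k$. This is a valuation because a domain over $k$ remains a domain over $k'$. Every element of $k'(X)$ has the form $f/g^p$ with $f,g\in K\otimes k'$, so log discrepancies can be computed on $K\otimes k'$. It follows that $A(v_{k'})=A(v)$ and $S(v_{k'})=S(v)$.

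\begin{lemma}\label{lem:basechange}
For every prime divisor $E'$ over $X_{k'}$, there is a prime divisor $E$ over $X$ with $A(E)=A(E')$ and $S(E)\ge S(E')$. In particular $\delta(X_{k'},\Delta_{k'})=\delta$.
\end{lemma}

\begin{proof}
Realize $E'$ as a smooth divisor on a smooth affine variety $Y'$ with a birational morphism to $X_{k'}$. Shrink $Y'$ so that the discrepancy divisor is $(A(E')-1)E'$. Spread out over an affine $k$-variety $T$ with $k(T)\subseteq k'$. After shrinking $T$, we get $\mathcal E\subset\mathcal Y\to X\times T$ with the following properties: $\mathcal Y$ and $\mathcal E$ are affine and smooth over $T$ with geometrically integral fibers, the maps $\mathcal Y_z\to X$ are birational for all closed points $z\in T$, and the discrepancy formula holds on these fibers. Let $E=\mathcal E_z$ for one such $z$. Then $A(E)=A(E')$.

Let $r\mid m$. The sections of the pullback of $mL$ to the subscheme $j\mathcal E$ form a flat $\cO(T)$-module. Elements of a flat module that are independent modulo the maximal ideal of $z$ are independent at the generic point. Applying this to the image of $R_m$, we get $\dim F^j_{\ord_E}R_m\ge\dim F^j_{\ord_{E'}}(R_m\otimes k')$ for all $j$ and $m$. So $S(E)\ge S(E')$. This proves $\delta(X_{k'},\Delta_{k'})\ge\delta$, and extension of valuations gives the reverse inequality.
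\end{proof}

\section{Valuations computing the $\delta$-invariant}\label{section3}

Without resolution of singularities, it is not clear that the inequality $A\ge\delta S$ extends from divisors to all valuations. In this section we prove that it does, and then construct a valuation for which it is an equality.

Let $t$ be a $p$-basis and $y=(y_1,\dots,y_n)$ a set of variables. Since $K/k(t)$ is finite and separable, there is a unique $k$-algebra homomorphism
$$\tau\colon K\to K[[y]],\qquad \tau(f)=\sum_\nu D_\nu(f)y^\nu,$$
with $D_0(f)=f$ and $\tau(t_i)=t_i(1+y_i)$. For a power series over a valued field $(H,w)$ and $s>0$, put
$$w_{[s]}\Bigl(\sum c_\nu y^\nu\Bigr)=\inf_\nu\,\bigl(w(c_\nu)+s|\nu|\bigr).$$
The series is \emph{$w_{[s]}$-convergent} if $w(c_\nu)+s|\nu|\to\infty$. By Gauss's lemma, $w_{[s]}$ is a valuation on the ring of convergent series, and it extends to the fraction field.

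\begin{lemma}\label{lem:taylor}
Let $A(v)<\infty$ and $\sigma>0$. There is a $p$-basis $t$ such that, for every $f\in K^*$, the series $\tau(f)$ is $v_{[2\sigma]}$-convergent and
$$v_{[2\sigma]}(\tau(f)-f)\ge v(f)+\sigma.$$
\end{lemma}

\begin{proof}
Fix $\epsilon>0$. We construct fields $K^p=K_0\subset\dots\subset K_n=K$ with $K_i=K_{i-1}(t_i)$ of degree $p$ over $K_{i-1}$. Every $K^p$-linear form on $K$ is $f\mapsto\phi(gf)^p$ for some $g$, and so is continuous because $a(v,\omega)<\infty$. Hence $K_{i-1}$ is closed in $K$. Take an element outside $K_{i-1}$ and subtract from it an almost closest element of $K_{i-1}$. This gives $t_i$ with
$$v(t_i-c)\le v(t_i)+\epsilon$$
for all $c\in K_{i-1}$, and hence for all $c$ in the completion $\widehat K_{i-1}$.

Let $\theta$ be algebraic of degree less than $p$ over $\widehat K_{i-1}$. As $t_i$ is purely inseparable over $\widehat K_{i-1}$, all conjugates of $\theta$ are at the same distance from $t_i$. Their average $c$ lies in $\widehat K_{i-1}$, so $v(t_i-\theta)\le v(t_i-c)\le v(t_i)+\epsilon$. It follows that $v(t_i-\theta)\le\min\{v(t_i),v(\theta)\}+\epsilon$. Factor a polynomial of degree less than $p$ into linear factors and use Gauss's lemma. We obtain
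$$v\Bigl(\sum_{j<p}c_jt_i^j\Bigr)\le\min_jv(c_jt_i^j)+(p-1)\epsilon\qquad\text{for } c_j\in K_{i-1}.$$
Combining these inequalities for $i=1,\dots,n$ gives $a(v,\dlog t)\le n\epsilon$.

For $\nu\ne0$, choose $q$ with $|\nu|<q\le p|\nu|$. Then $D_\nu$ is $K^q$-linear, and \eqref{eq:expansion} gives $D_\nu(f)=\sum_\alpha\binom\alpha\nu f_\alpha^qt^\alpha$. By \eqref{eq:terms}, $v(D_\nu f)\ge v(f)-pn\epsilon|\nu|$. It remains to take $\epsilon=\sigma/(pn)$.
\end{proof}

\begin{proposition}\label{prop:approx}
Let $A(v)<\infty$, let $Z\subset K^*$ be finite, and let $\epsilon>0$. There is a divisorial or trivial valuation $w$ such that $|w(f)-v(f)|<\epsilon$ for $f\in Z$, and $A(w)<A(v)+\epsilon$.
\end{proposition}

\begin{proof}
Take a rational $\sigma>0$ with $2n\sigma<\epsilon$, put $s=2\sigma$, and choose $t$ by Lemma \ref{lem:taylor}. Write $\omega=g\dlog t$. Enlarge $Z$ so that it contains $g,s_0,\dots,s_n$ and generates the field $K$ over $k$.

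\emph{Step 1.} We claim that if a valuation $w'$ is close enough to $v$ on a suitable finite subset of $K^*$, then for all $f\in Z$ the series $\tau(f)$ is $w'_{[s]}$-convergent and $w'_{[s]}(\tau(f))=w'(f)$.

Fix $f\in Z$. Choose $P\in k[t][U]$ with $P(f)=0$ and $c:=P'(f)\ne0$. Applying $\tau$ to the coefficients gives $Q\in K[y][U]$ with $Q(\tau(f))=0$ and $Q'(\tau(f))=\tau(c)$. Let $f_N\in K[y]$ be the truncation of $\tau(f)$ in degree $N$, and write
$$c^{-1}Q(f_N+U)=U-\sum_{j\ge0}b_jU^j,\qquad b_j\in K[y].$$
The polynomials $b_0$ and $b_1$ have no constant term. As $N\to\infty$, with respect to $v_{[s]}$ we have $b_0\to0$ and $b_1\to1-\tau(c)/c$, while the other $b_j$ stay bounded. So we can choose first $\lambda$ and then $N$ such that
$$\lambda>v(f),\qquad v_{[s]}(f_N-f)>v(f),\qquad v_{[s]}(b_j)+(j-1)\lambda>0\quad\text{for all }j.$$
These strict inequalities involve finitely many elements of $K$. They remain true when $(v,s)$ is replaced by $(w',s')$, with $w'$ close to $v$ on those elements and $s'$ slightly smaller than $s$.

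The series $\tau(f)-f_N$ is the $(y)$-adic limit of the iterates of $U\mapsto\sum b_jU^j$, starting from $U=0$. Every iterate has $w'_{[s']}\ge\lambda$, so the limit does too. As $s'<s$, the claim follows.

\emph{Step 2.} Divisorial valuations are dense for pointwise convergence, in any characteristic \cite[Theorem 2.14]{BJ22}. So we may take $w'$ divisorial with rational values. By Step 1, the field $\tau(K)$ lies in the fraction field of the $w'_{[s]}$-convergent series. Define
$$w=w'_{[s]}\circ\tau.$$
Then $w=w'$ on $Z$, and $w$ has rational values. The valuation $w'_{[s]}$ is Abhyankar over $k$ on $K(y)$, and hence on the finite extension generated by $\tau(K)$. By Abhyankar's inequality for field extensions, its restriction to the subfield $\tau(K)$ is Abhyankar as well. Thus $w$ is divisorial or trivial.

Under $\tau$, the derivation $\partial_i=t_i\,\partial/\partial t_i$ becomes $(1+y_i)\,\partial/\partial y_i$. Therefore $w(\partial_if)\ge w(f)-s$ for all $f\in K$. Let $t'$ be a $p$-basis adapted to $w$; any $p$-basis will do if $w$ is trivial. Since $\dlog t'=\det(\partial_it'_j/t'_j)\dlog t$, formulas \eqref{eq:basic} and \eqref{eq:adapted} give $a(w,\dlog t)\le ns$. Hence
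$$A(w)\le w(g)+w(L)+ns,\qquad\text{while}\qquad A(v)\ge v(g)+v(L).$$
Taking $w'$ close enough to $v$ on $Z$ finishes the proof.
\end{proof}

\begin{corollary}\label{cor:allval}
Every valuation $v$ with $A(v)<\infty$ satisfies $A(v)\ge\delta S(v)$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:uniform}, $(1+\epsilon_m)A(w)\ge\delta S_m(w)$ for all divisorial or trivial $w$. Apply Proposition \ref{prop:approx} to a set $Z$ containing the $s_i$ and an orthogonal basis of $R_m$ for $F_v$. Letting $\epsilon\to0$, we get $(1+\epsilon_m)A(v)\ge\delta S_m(v)$. Now let $m\to\infty$.
\end{proof}

We say that a nontrivial valuation $v$ \emph{computes} $\delta$ if $A(v)<\infty$ and $A(v)=\delta S(v)$.

\begin{proposition}\label{prop:exist}
If $\delta>0$, then $\delta$ is computed by a valuation on $X_{k'}$ for some algebraically closed field $k'\supseteq k$.
\end{proposition}

\begin{proof}
Choose divisorial valuations $v_i$ with $A(v_i)=1$ and $S(v_i)\to1/\delta$. Comparing $v_i$ with the trivial valuation in Lemma \ref{lem:gain}, we get $F_{v_i}(f)\le\frac{n+1}{\delta}\deg f$ for all nonzero sections $f$.

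Let $k'$ be the ultrapower of $k$ for a nonprincipal ultrafilter on $\bN$. It is algebraically closed. A nonzero $f\in K\otimes k'$ is represented by a sequence of nonzero elements $f_i$ of a finite dimensional subspace of $K$. The numbers $v_i(f_i)$ are bounded, since the $f_i$ are ratios of sections of a fixed degree. Their limit $v(f)$ along the ultrafilter defines a valuation $v$ on $X_{k'}$.

We have $v(L)=\lim v_i(L)$, and the inequalities \eqref{eq:basic} pass to the limit. So $A(v)\le1$. A sequence of bases of $R_m$ represents a basis of $R_m\otimes k'$, so $S_m(v)\ge\lim S_m(v_i)$. Lemma \ref{lem:uniform} now gives $1/\delta\le(1+\epsilon_m)S_m(v)+\epsilon_m$, and hence $S(v)\ge1/\delta$. By Lemma \ref{lem:basechange} and Corollary \ref{cor:allval}, $v$ computes $\delta$.
\end{proof}

The upper bound on $\delta$ enters only through the next lemma. Put
$$c_\delta=\min\Bigl\{\frac{\delta}{n+1},\ 1-\frac{n\delta}{n+1}\Bigr\}.$$
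This number is positive exactly when $0<\delta<\frac{n+1}{n}$.

\begin{lemma}\label{lem:cost}
In the situation of Lemma \ref{lem:gain}, suppose that $v$ computes $\delta$. Then
$$A(u)+b-A(v)\ge c_\delta M.$$
\end{lemma}

\begin{proof}
By Corollary \ref{cor:allval} and Lemma \ref{lem:gain},
$$A(u)+b\ge\delta(S(u)+b)+(1-\delta)b\ge A(v)+\frac{\delta M}{n+1}+(1-\delta)b,$$
and $0\le b\le M$.
\end{proof}

\section{Compatible filtrations}\label{section4}

In this section we pass from compatible filtrations to valuations, and deduce that minimizers are Abhyankar. The first proof uses the classical procedures for making a seminorm multiplicative \cite[Section 1.3.2]{BGR84}. What has to be checked is that they keep the Cartier operator under control.

\begin{proposition}\label{prop:extract}
Let $F$ be an $a$-compatible filtration with $F(h_0)<\infty$, and let $g$ be a nonzero section divisible by $h_0$. Then there are a valuation $u$ and a number $b\ge0$ such that
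$$F_{u,b}\ge\hF,\qquad F_{u,b}(g)=\hF(g),\qquad A(u)+b\le a.$$
\end{proposition}

\begin{proof}
Call a filtration $G$ \emph{admissible} if $G(f^j)=jG(f)$ for all sections $f$ and all $j\ge1$, and if
\begin{equation}\label{eq:star}
G(f)\le(q-1)(G(h)+a)
\end{equation}
whenever $r\mid m$, $h\in R_m$, $f\in R_{(q-1)(m+1)}$ and $\phi^e(fh)=h\neq 0$.

By \eqref{eq:izumi}, $F$ is linearly bounded. We check that $\hF$ is admissible. Let $f,h$ be as above, and put $N=\frac{q^j-1}{q-1}$. Then $\phi^{ej}(f^Nh)=h$, so compatibility gives $F(f^N)\le(q^j-1)(F(h)+a)$. Dividing by $N$ and letting $j\to\infty$, we get \eqref{eq:star} for $\hF$, because $F(h)\le\hF(h)$.

Let $G$ be admissible, and let $z$ be a section with $G(z)<\infty$. Define
$$G_z(f)=\lim_{j\to\infty}\bigl(G(z^jf)-jG(z)\bigr).$$
The sequence is nondecreasing. The limit $G_z$ is a filtration, and it satisfies
$$G_z\ge G,\qquad G_z(f^i)=iG_z(f),\qquad G_z(zf)=G(z)+G_z(f).$$
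It is admissible, as one sees by applying \eqref{eq:star} to $z^{(q-1)j}f$ and $z^jh$ with $r\mid j$.

Consider the set of admissible $G\ge\hF$ such that $G(gf)=\hF(g)+G(f)$ for all $f$. It contains $\hF_g$, and it is closed under suprema of chains and under the operations $G\mapsto G_z$. Let $G$ be a maximal element. Then $G_z=G$ whenever $G(z)<\infty$, so $G(zf)=G(z)+G(f)$ for all sections $z$ and $f$. We have $G(h_0)\le G(g)=\hF(g)<\infty$. By Lemma \ref{lem:ring}(2) and \eqref{eq:star}, $G$ is therefore finite on all nonzero sections.

Define a valuation $u$ of $K$ by $u(f/f')=G(f)-G(f')$ for sections of equal degree. The difference $G(f)-F_u(f)$ depends only on $\deg f$ and is additive, so it equals $b\deg f$ for some $b$. Some $s_i$ has $F_u(s_i)=0$, so $b\ge0$. Thus $G=F_{u,b}$.

Finally, let $f\in K$ satisfy $\phi(f)=1$. Choose a multiple $m$ of $r$ and a nonzero $h\in R_m$ with $fh^{p-1}\in R_{(p-1)(m+1)}$. Applied to $fh^{p-1}$ and $h$, inequality \eqref{eq:star} reads $\frac{u(f)}{p-1}+u(L)+b\le a$. Taking the supremum over $f$ gives $A(u)+b\le a$.
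\end{proof}

\begin{theorem}\label{thm:abhyankar}
If $0<\delta<\frac{n+1}{n}$, then every valuation $v$ computing $\delta$ is Abhyankar.
\end{theorem}

\begin{proof}
Put $d=d(v)$. Let $m$ be a positive multiple of $r$, and let $j\ge1$ satisfy $\binom{j-1+d}{d}<N_m$. We will show that $j\le 2nm/c_\delta$. This implies $N_m=O(m^d)$, and hence $d=n$.

\emph{Step 1: a linear form with high vanishing order.}
Let $f_1,\dots,f_N$ be an orthogonal basis of $R_m$ for $F_v$. Put $\gamma_i=v(f_i)$, and let $\Gamma\subset\bR$ be the group generated by the $\gamma_i$. Extend $v$ to the group algebra $K[\Gamma]$ by
$$v\Bigl(\sum g_\gamma\theta^\gamma\Bigr)=\min_\gamma\,(v(g_\gamma)+\gamma),$$
and then to an algebraic closure $H$ of its fraction field. Let $\cO_H$ be the valuation ring and $\kappa$ the residue field, which is algebraically closed. Since $\operatorname{tr.deg}(H/K)=\operatorname{rank}\Gamma$, Abhyankar's inequality gives $\operatorname{tr.deg}(\kappa/k)\le d$.

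Put $z_i=f_i\theta^{-\gamma_i}\in\cO_H$, with residue $\bar z_i$. Let $Q_1,\dots,Q_l\in k[Z_1,\dots,Z_N]$ generate the ideal of relations among the $\bar z_i$. They define a $k$-variety of dimension at most $d$. The $\kappa$-point $\bar z$ lies over its generic point, so it is a smooth point. Thus the ideal $(Q_1,\dots,Q_l)+(Z-\bar z)^j$ of $\kappa[Z]$ has colength at most $\binom{j-1+d}{d}<N$, and it contains a nonzero linear form. Lift the coefficients of this form to elements $c_i\in\cO_H^*\cup\{0\}$. In $\cO_H[Z]$ we then have
\begin{equation}\label{eq:relation}
\sum_ic_iZ_i\in P+(Q_1,\dots,Q_l)+(Z-z)^j,
\end{equation}
where all coefficients of the polynomial $P$ have positive value. Choose $\sigma>0$ so small that these coefficients and the elements $Q_i(z)$ all have value at least $j\sigma$.

\emph{Step 2: a compatible filtration.}
Choose $t$ by Lemma \ref{lem:taylor} for this $\sigma$, and extend $\tau$ to an $H$-linear map $\tau\colon K\otimes_kH\to H[[y]]$. This is the Taylor expansion at the smooth $H$-point of the variety $X_H$ given by $K\subset H$, so it is injective. Put $W=v_{[2\sigma]}\circ\tau$. Then $W=v$ on $K\otimes1$. For $\bar f\in R_i\otimes\kappa$, define
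$$F(\bar f)=\sup\{W(f)+i\,v(L)\mid f\in R_i\otimes\cO_H\text{ lifts }\bar f\}.$$
This is a filtration of $R\otimes\kappa$, and $F\ge F_{v_\kappa}$. Finitely many Taylor coefficients form a system of linear coordinates on $R_{m_0}\otimes H$, so $W$ is bounded above on the lifts of $h_0$. Thus $F(h_0)<\infty$.

We claim that $F$ is $(A(v)+2n\sigma)$-compatible. The Cartier operator on forms over $H[[y]]$ is
$$\sum c_\nu y^\nu\dlog y\mapsto\sum c_{p\nu}^{1/p}y^\nu\dlog y,$$
and Taylor expansion commutes with the Cartier operators. If $\omega=g\dlog t$, then the expansion of $\omega$ is $\tau(g)\prod_i\frac{y_i}{1+y_i}\cdot\dlog y$. The coefficient of $\dlog y$ has value $\lambda=v(g)+2n\sigma\le a(v,\omega)+2n\sigma$. Hence
$$W(\phi(f))+\lambda\ge\frac{W(f)+\lambda}{p}\qquad\text{for }f\in K\otimes H.$$
The maps $\phi^e$ of Lemma \ref{lem:ring}(1) preserve $R\otimes\cO_H$ and commute with reduction to $\kappa$. The claim follows by iteration.

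\emph{Step 3: the bound on $j$.}
Substitute $Z_i=f_i\otimes\theta^{-\gamma_i}$ in \eqref{eq:relation}. We have $W(Z_i)=0$, and $W(Z_i-1\otimes z_i)\ge\sigma$ by Lemma \ref{lem:taylor}. If $Q_i(z)=\sum g_\gamma\theta^\gamma$, then $Q_i(Z)=\sum g_\gamma\otimes\theta^\gamma$, so $W(Q_i(Z))\ge v(Q_i(z))\ge j\sigma$. Therefore $W(\sum c_iZ_i)\ge j\sigma$.

Let $\gamma=\max\{\gamma_i\mid c_i\ne0\}$. The element $\sum_if_i\otimes c_i\theta^{\gamma-\gamma_i}$ lies in $R_m\otimes\cO_H$ and has $W\ge\gamma+j\sigma$. Its reduction $\bar f=\sum_{\gamma_i=\gamma}f_i\otimes\bar c_i$ is nonzero, and $v_\kappa(\bar f)=\gamma$. Hence
$$F(\bar f)\ge F_{v_\kappa}(\bar f)+j\sigma.$$
Proposition \ref{prop:extract}, applied over $\kappa$, gives $F_{u,b}\ge F$ with $A(u)+b\le A(v)+2n\sigma$. By Lemma \ref{lem:basechange}, $v_\kappa$ computes $\delta(X_\kappa,\Delta_\kappa)=\delta$. Lemma \ref{lem:cost} now gives $2n\sigma\ge c_\delta\, j\sigma/m$, as required.
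\end{proof}

\section{The optimal destabilization conjecture}\label{section5}

We use the following theorem of Knaf and Kuhlmann \cite[Theorem 1.1]{KK05}. Let $v$ be an Abhyankar valuation of rational rank $\rho$, and let $Z$ be a finite set of nonzero elements of its valuation ring. Then $v$ is centered at a smooth point of codimension $\rho$ on some model of $K$, at which every element of $Z$ is a unit times a monomial in suitable regular parameters $t_1,\dots,t_\rho$. (Their separability hypothesis holds since $k$ is perfect.)

Choose $Z$ so that its values span the value group over $\bQ$. Then the numbers $\xi_i=v(t_i)$ are rationally independent. Distinct monomials thus have distinct values, and $v=v_\xi$.

\begin{proposition}\label{prop:rigid}
Suppose that $0<\delta<\frac{n+1}{n}$ and that $v$ computes $\delta$. There are positive integers $l,l'$ with the following property. If a valuation $u$ and a number $b\ge0$ satisfy
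$$A(u)+b\le A(v)\qquad\text{and}\qquad F_{u,b}\ge F_v\ \text{ on }R_l\text{ and }R_{l'},$$
then $F_{u,b}=F_v$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:abhyankar} and the discussion above, $v$ is monomial. Let $t$ be an adapted $p$-basis. Let $r\mid m$ and $g\in R_{qm}$, and expand $g=\sum g_\alpha^qt^\alpha$. For a prime divisor $D$ on $X$, \eqref{eq:terms} gives
$$\ord_D(g_\alpha)+m\,\ord_D(L)\ge-\sum_i|\ord_D(t_i)|-\frac{q-1}{q}\bigl(1+\ord_D(\dlog t)\bigr).$$
The left side is an integer. The right side is bounded below independently of $m$, $q$ and $g$, and it exceeds $-1$ outside a fixed finite set of $D$. So we can fix a positive multiple $l$ of $r$ and a nonzero $h\in R_l$ such that $hg_\alpha\in R_{m+l}$ in all cases, and such that $ht_i\in R_l$ for all $i$. Now choose a multiple $m$ of $r$ with $(n+1)l/m<c_\delta$, and put $l'=m+l$.

Let $u,b$ be as in the statement. The function $\Psi=F_{u,b}-F_v$ on nonzero sections is additive under products. Put
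$$M=\sup\frac{\Psi(f)}{\deg f},\qquad M'=\max\Bigl\{0,\ -\inf\frac{\Psi(f)}{\deg f}\Bigr\}.$$
Both numbers are finite by \eqref{eq:izumi}. On $R_l$ we have $0\le\Psi\le lM$. In particular $M\ge0$, and
$$|u(t_i)-v(t_i)|=|\Psi(ht_i)-\Psi(h)|\le lM.$$

For nonzero $g\in R_{qm}$, we have $h^qg=\sum_\alpha t^\alpha(hg_\alpha)^q$ with $hg_\alpha\in R_{l'}$. Therefore
\begin{align*}
F_{u,b}(h^qg)&\ge\min_\alpha\bigl(u(t^\alpha)+qF_{u,b}(hg_\alpha)\bigr)\\
&\ge\min_\alpha\bigl(v(t^\alpha)+qF_v(hg_\alpha)\bigr)-qnlM\ \ge\ F_v(h^qg)-qnlM.
\end{align*}
The last inequality follows from \eqref{eq:terms} and \eqref{eq:adapted}. Thus $\Psi(g)\ge-q(n+1)lM$. Given any nonzero section $f$ of positive degree, apply this for large $q$ to $g=f^if'$, where $f'$ is taken from a fixed finite set of sections so as to make $\deg g=qm$. Letting $q\to\infty$, we obtain
$$M'\le\frac{(n+1)l}{m}\,M.$$

On the other hand, $F_{u,b+M'}\ge F_v$. So Lemma \ref{lem:cost} gives
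$$M'\ge A(u)+b+M'-A(v)\ge c_\delta(M+M')\ge c_\delta M.$$
By the choice of $m$, the last two displays force $M=M'=0$.
\end{proof}

\begin{theorem}\label{thm:linear}
Suppose that $0<\delta<\frac{n+1}{n}$ and that $v$ computes $\delta$. Then $v=v_\xi$ is a monomial valuation with rationally independent weights, and $v_{\xi+\eta}$ computes $\delta$ for all sufficiently small $\eta\in\bR^\rho$.
\end{theorem}

\begin{proof}
The first assertion was shown above. Let $l,l'$ be given by Proposition \ref{prop:rigid}, and fix bases of $R_l$ and $R_{l'}$ that are orthogonal for $F_v$.

For $f\in K^*$, the function $\xi'\mapsto v_{\xi'}(f)$ is piecewise linear with rational coefficients. So is $\xi'\mapsto v_{\xi'}(L)$. By \eqref{eq:basic} and \eqref{eq:adapted}, the same is true of $\xi'\mapsto A(v_{\xi'})$. Since $\xi$ lies on no rational hyperplane through the origin, each of these functions is linear near $\xi$. Hence, for small $\eta$, the valuations $v_\pm=v_{\xi\pm\eta}$ satisfy
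\begin{equation}\label{eq:average}
A(v_+)+A(v_-)=2A(v),\qquad F_{v_+}(f)+F_{v_-}(f)=2F_v(f),
\end{equation}
where $f$ is any element of the two fixed bases.

Let $F$ be the midpoint of $F_{v_+}$ and $F_{v_-}$, defined by
$$F^\lambda R_m=\sum_{\lambda_++\lambda_-=2\lambda}F_{v_+}^{\lambda_+}R_m\cap F_{v_-}^{\lambda_-}R_m.$$
This is a linearly bounded filtration with $F\ge\frac12(F_{v_+}+F_{v_-})$. A common orthogonal basis for $F_{v_+}$ and $F_{v_-}$ is orthogonal for $F$, and on such a basis equality holds. Hence
\begin{equation}\label{eq:midpoint}
2S(F)=S(v_+)+S(v_-).
\end{equation}
Apply the additive map $\phi^e$ to each summand in the definition of $F$. Since $F_{v_\pm}$ is $A(v_\pm)$-compatible, \eqref{eq:average} shows that $F$ is $A(v)$-compatible. It also shows that $F\ge F_v$ on the two fixed orthogonal bases, and hence on all of $R_l$ and $R_{l'}$.

Let $f$ be any nonzero section, and apply Proposition \ref{prop:extract} to $F$ and $g=h_0f$. The resulting pair $(u,b)$ satisfies the hypotheses of Proposition \ref{prop:rigid}, so $F_{u,b}=F_v$. Therefore
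$$\hF(h_0f)=F_v(h_0f)\ge F_v(f).$$
Multiplication by $h_0$ embeds $R_m$ in $R_{m+m_0}$, and $N_{m+m_0}/N_m\to1$. So $S(\hF)\ge S(v)$. Together with \eqref{eq:homog}, \eqref{eq:midpoint} and \eqref{eq:average}, this gives
$$\delta\bigl(S(v_+)+S(v_-)\bigr)\ge2\delta S(v)=2A(v)=A(v_+)+A(v_-).$$
By Corollary \ref{cor:allval}, $A(v_\pm)\ge\delta S(v_\pm)$. Hence both $v_+$ and $v_-$ compute $\delta$.
\end{proof}

\begin{theorem}\label{thm:main}
If $0<\delta<\frac{n+1}{n}$, then there is a prime divisor $E$ over $X$ with $A(E)=\delta S(E)$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:exist}, some valuation on $X_{k'}$ computes $\delta$, for an algebraically closed field $k'\supseteq k$. Apply Theorem \ref{thm:linear} over $k'$ with $\xi+\eta$ rational. This gives a prime divisor $E'$ over $X_{k'}$ with $A(E')=\delta S(E')$. By Lemma \ref{lem:basechange}, there is a prime divisor $E$ over $X$ with $A(E)\le\delta S(E)$. Equality holds by the definition of $\delta$.
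\end{proof}

\begin{theorem}\label{thm:criteria}
For any log Fano pair $(X,\Delta)$ over $k$ and any $0<\mu\le1$, the following are equivalent:
\begin{enumerate}
\item $\delta>\mu$.
\item The numbers $A(E)-\mu S(E)$, for $E$ over $X$, have a positive lower bound.
\item $A(E)-\mu S(E)>0$ for every prime divisor $E$ over $X$.
\end{enumerate}
\end{theorem}

\begin{proof}
$(1)\Rightarrow(2)$: We argue as in \cite[Theorem 3.6]{ZZ19}. The number $rA(E)$ is a positive integer, so $A(E)-\mu S(E)\ge(1-\mu/\delta)A(E)\ge(1-\mu/\delta)/r$.

$(2)\Rightarrow(3)$ is clear.

$(3)\Rightarrow(1)$: We have $\delta\ge\mu$. If $\delta=\mu$, then $0<\delta\le1$, and Theorem \ref{thm:main} gives a prime divisor with $A(E)=\mu S(E)$. This contradicts (3).
\end{proof}

\end{document}
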